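\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Energy minimizing maps in dimension seven]{Rotational Symmetry of Energy Minimizing Maps in Dimension Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Seven is the lowest dimension in which an energy minimizing map into a closed hemisphere, or into a sphere of large dimension, can be singular. We prove that for these targets $x/|x|$ is, up to isometry, the only nonconstant minimizing tangent map on $\R^7$. The main step is a spectral gap theorem for harmonic maps from $S^6$ to spheres. We deduce that every energy minimizing map from $\R^7$ to a closed hemisphere is rotationally symmetric.
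\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open and let $U:\Omega\to S^k\subset\R^{k+1}$ be of class $W^{1,2}_{\mathrm{loc}}$. We call $U$ \emph{energy minimizing} if no compactly supported modification with values in $S^k$ lowers $\int|\nabla U|^2$. Such a map is a weak solution of the harmonic map equation
\begin{equation}\label{eq:harmonic}
\Delta U+|\nabla U|^2U=0.
\end{equation}
Replacing $U_{k+1}$ by $|U_{k+1}|$ preserves the energy. A map which minimizes among maps into the closed hemisphere $S^k_+=\{y\in S^k:y_{k+1}\ge0\}$ is therefore energy minimizing in this sense. A \emph{minimizing tangent map} is an energy minimizing map on $\R^n$ which is homogeneous of degree zero. These maps model the singularities of minimizers \cite{SU82}.

Schoen and Uhlenbeck \cite{SU84} proved that for the targets $S^k_+$, and $S^k$ with $k\ge10$, the singular set of a minimizer is empty if $n\le6$, is discrete if $n=7$, and has dimension at most $n-7$ in general. Giaquinta and Sou\v{c}ek \cite{GS} also treated the hemisphere, and Okayasu \cite{Ok} and Lin--Wang \cite{LW} improved the results for smaller spheres. The number seven is sharp, since J\"ager and Kaul \cite{JK} showed that the \emph{equator map} $(x/|x|,0)$ from $\R^n$ to $S^n$ is minimizing when $n\ge7$.

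It is then natural to ask which singularities occur in the first singular dimension. Brezis, Coron and Lieb \cite{BCL} proved that $x/|x|$ is the only one for maps from $\R^3$ to $S^2$, and Nakajima \cite{Na} proved the same for maps from $\R^4$ to $S^3$. To our knowledge, the question has remained open in dimension seven. We answer it for all hemispheres and for all spheres of large dimension.

\begin{theorem}\label{Ttangent}
Let $U:\R^7\to S^k$ be a nonconstant minimizing tangent map, and assume one of the following:
\begin{itemize}
\item $U$ takes values in a closed hemisphere, with $k$ arbitrary; or
\item $k\ge10^4$.
\end{itemize}
Then $U(x)=Ox/|x|$ for a linear isometric embedding $O:\R^7\to\R^{k+1}$.
\end{theorem}

The bound $10^4$ has not been optimized. Our argument does not cover maps into smaller spheres whose image lies in no closed hemisphere. For hemispheres we also obtain a Liouville-type theorem, with no hypothesis at infinity.

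\begin{theorem}\label{Tentire}
Let $U:\R^7\to S^k_+$ be nonconstant and energy minimizing. Then there are a point $p$, a linear isometric embedding $O$, a unit vector $\mathbf n\perp O(\R^7)$ and a function $\theta$ such that
\[
U(p+x)=\sin\theta(|x|)\,\frac{Ox}{|x|}+\cos\theta(|x|)\,\mathbf n .
\]
\end{theorem}

Both results come from a gap theorem (Theorem \ref{Tgap}). For a nonconstant harmonic map $u:S^6\to S^k$, the lowest eigenvalue of $-\Delta-|\nabla u|^2$ equals $-6$ if $u$ is a linear isometric embedding. We show that in every other case, and for every $k$, it is less than the stability threshold $-25/4$.

We prove this by bounding the $L^2$ distance from $u$ to the nearest linear isometric embedding both from below and from above, in terms of the excess energy of $u$. The two bounds are incompatible unless the excess vanishes. We start from the stability inequality and Bochner argument of Schoen--Uhlenbeck \cite{SU84}. The lower bound uses Carlen and Loss's method for Nash's inequality \cite{CL}, and the upper bound uses the stress-energy tensor of Baird--Eells \cite{BE}. Theorem \ref{Tentire} is then an analogue of the work of Simon--Solomon \cite{SS} on minimal hypersurfaces asymptotic to quadratic cones.

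Theorem \ref{Ttangent} has a well-known counterpart for area: are the quadratic cones the only singular minimizing hypercones in $\R^8$? That problem is open (see \cite{HZ}), and it involves the same two numbers. Simons \cite{Ss} showed that the lowest eigenvalue of $-\Delta-|A|^2$ on a non-flat link is at most $-6$, while stability requires it to be at least $-25/4$. A positive gap below $-6$ for non-quadratic cones is obtained in \cite{Fr}, where it is noted that a gap larger than $1/4$ would give the classification. Theorem \ref{Tgap} provides a gap of this size for harmonic maps.

\section{Stability Operator for Tangent Maps}

In this section and the next, integrals are taken over $S^6$ with respect to the uniform probability measure, unless another domain is shown, and $\norm{\cdot}$ is the $L^2$ norm. The coordinate functions $x_1,\dots,x_7$ satisfy $\int x_ax_b=\delta_{ab}/7$, and each is distributed on $[-1,1]$ with density $\frac{15}{16}(1-\xi^2)^2$. The eigenvalues of $-\Delta$ are $\lambda_\ell=\ell(\ell+5)$.

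Let $u:S^6\to S^k$ be a smooth nonconstant harmonic map and put $e=|\nabla u|^2$, so that $-\Delta u=eu$. Fix $\kappa=0.9998$, and define
\[
Q(f,g)=\int\langle\nabla f,\nabla g\rangle+\Big(\frac{25}{4}-\kappa e\Big)fg .
\]
We will study maps satisfying
\begin{equation}\label{eq:stable}
Q(f,f)\ge0\quad\text{for every Lipschitz function } f:S^6\to\R .
\end{equation}

\begin{lemma}[cf.\ \cite{SU84}]\label{Lstable}
Suppose that $U(x)=u(x/|x|)$ is energy minimizing. If $u$ takes values in a hyperplane through the origin, or if $k\ge10^4$, then \eqref{eq:stable} holds.
\end{lemma}

\begin{proof}
The second variation formula gives
\[
\int_{\R^7}|\nabla V|^2-|\nabla U|^2|V|^2\ge0
\]
for $\R^{k+1}$-valued fields $V\perp U$ with compact support in $\R^7\setminus\{0\}$. In the first case take $V=F\mathbf n$, with $\mathbf n$ the unit normal of the hyperplane. In the second case take $V=F(\mathbf e_i-U_iU)$ and sum over the standard basis of $\R^{k+1}$. This gives
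\[
\int_{\R^7}k|\nabla F|^2-(k-2)|\nabla U|^2F^2\ge0 .
\]
In both cases $\kappa\int_{\R^7}|\nabla U|^2F^2\le\int_{\R^7}|\nabla F|^2$. Now let $F=\varphi(|x|)f(x/|x|)$, and recall that the infimum of $\int_0^\infty\varphi'^2r^6\,dr\big/\int_0^\infty\varphi^2r^4\,dr$ is $25/4$.
\end{proof}

We next record two conservation laws. Write $\nabla_af=\langle\nabla f,\nabla x_a\rangle$.

\begin{lemma}[cf.\ \cite{BE}]
For $a=1,\dots,7$,
\begin{equation}\label{eq:stress}
\int e\,x_a=0,\qquad \int 2|\nabla_au|^2+5x_a^2e=\int e .
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be the metric of $S^6$. The tensor $\langle du,du\rangle-\frac e2g$ is divergence free, so for every smooth function $Y$,
\[
2\int\nabla^2Y(\nabla u,\nabla u)=\int e\,\Delta Y .
\]
Apply this to $Y=x_a$, whose Hessian is $-x_ag$, and to $Y=x_a^2/2$, whose Hessian is $dx_a\otimes dx_a-x_a^2g$.
\end{proof}

From here to the end of Section \ref{Sdistance} we assume \eqref{eq:stable}. In particular, $Q$ obeys the Cauchy--Schwarz inequality. Expand $u$ in spherical harmonics as
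\[
u=c+Bx+w,
\]
where $c$ is constant, $B$ is linear, and $w$ contains only harmonics of degree at least two. Set
\[
\bar e=\int e,\qquad s=\bar e-6,\qquad E=\norm{\nabla w}^2,\qquad W=|c|^2+\norm{w}^2 .
\]
Since $\norm{Bx}^2=1-W$, we have
\begin{equation}\label{eq:basic}
s=E-6W,\qquad \norm{w}^2\le\frac E{14},\qquad \varepsilon:=Q(1,1)=0.2512-\kappa s\ge0 .
\end{equation}
The next lemma shows that the excess $s$ controls the nonlinear part of $u$.

\begin{lemma}\label{Lsmall}
We have $s\ge0$ and
\begin{equation}\label{eq:small1}
E\le2s,\qquad W\le s/6,\qquad |c|^2\le0.021s .
\end{equation}
If $s\ge0.1$, then
\begin{equation}\label{eq:small2}
E\le1.87s,\qquad W\le0.145s .
\end{equation}
\end{lemma}

\begin{proof}
Bochner's formula gives $\frac12\Delta e\ge|\nabla du|^2+5e-\frac56e^2$, where $\nabla du$ is the covariant Hessian of the map. Hence
\[
\int\big|\nabla|du|\big|^2\le\frac56\int e^2-5\bar e .
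\]
Taking $f=|du|$ in \eqref{eq:stable}, we obtain $(\kappa-\frac56)\int e^2\le\frac54\bar e$, so $\int e^2\le8\bar e$. Since $\int e^2=\norm{\Delta u}^2$ and $\lambda_\ell(\lambda_\ell-6)\ge112$ for $\ell\ge2$,
\[
112\norm{w}^2\le\int e^2-6\bar e\le2\bar e .
\]
The equation gives $\int eu=0$. By \eqref{eq:stress}, this means that
\begin{equation}\label{eq:mean}
\bar e\,c=-\int ew .
\end{equation}
Thus $\bar e^2|c|^2\le8\bar e\cdot\bar e/56$. As $\bar e>0$, we conclude that $|c|^2\le1/7$. From \eqref{eq:basic},
\begin{equation}\label{eq:slower}
s\ge\tfrac47E-6|c|^2,
\end{equation}
and in particular $\bar e\ge36/7$.

Choose a unit vector $\mathbf n$ with $c=|c|\mathbf n$, and let $f=w\cdot\mathbf n$. By \eqref{eq:mean}, $Q(1,f)=\kappa\bar e|c|$. Also $Q(f,f)\le(1+\frac{25}{56})E$. Therefore
\begin{equation}\label{eq:cbound}
|c|^2\le\frac{81\,\varepsilon}{56\,\kappa^2\bar e^2}\,E .
\end{equation}
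We use this three times. First, $\bar e\ge36/7$ gives $\varepsilon\le1.11$ and $|c|^2\le0.061E$, so $s\ge0$ by \eqref{eq:slower}. Next, $\bar e\ge6$ gives $\varepsilon\le0.2512$ and $|c|^2\le0.0101E$, so $s\ge0.51E$. Finally, if $\bar e\ge6.1$, then $\varepsilon\le0.1513$ and $|c|^2\le0.0059E$, so $s\ge0.536E$. The bounds on $W$ follow from $6W=E-s$.
\end{proof}

\section{Distance to the Equator Map}\label{Sdistance}

Condition \eqref{eq:stable} is unchanged if we include $S^k$ in a larger sphere, so we may assume $k\ge6$. By the singular value decomposition, after orthogonal changes of coordinates in the domain and target,
\[
Bx=(b_1x_1,\dots,b_7x_7,0,\dots,0),\qquad b_a\ge0 .
\]
Regard $x$ as a map into $S^k$ through the inclusion $\R^7\subset\R^{k+1}$. In this section we estimate
\begin{equation}\label{eq:D}
D:=7\norm{u-x}^2=\sum_{a=1}^7(1-b_a)^2+7W
\end{equation}
from both sides. We begin with the lower bound.

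\begin{proposition}\label{Plower}
We have $D\ge3.28s$. If $s\ge0.1$, then $D\ge(2.96+12s)s$.
\end{proposition}

The proof needs two inequalities of Nash type on $S^6$.

\begin{lemma}[cf.\ \cite{CL}]\label{Lnash}
Every Lipschitz function $t\ge0$ on $S^6$ satisfies
\[
\int t^2\le\frac1{24}\int|\nabla t|^2+\frac{81}{17}\Big(\int t\Big)^2,
\qquad
\int t^2\le\frac1{36}\int|\nabla t|^2+11\Big(\int t\Big)^2 .
\]
\end{lemma}

\begin{proof}
Spherical symmetrization preserves $\int t$ and $\int t^2$ and does not increase $\int|\nabla t|^2$ (see \cite{Ba}). We may therefore assume that $t$ is a nondecreasing function of $\xi=x_1$.

Consider a cap $C=\{\xi\ge\xi_0\}$ of measure $|C|$. Let $\lambda$ be its first nonzero Neumann eigenvalue among functions of $\xi$, and let $t_C$ be the mean of $t$ on $C$. Since $0\le t\le t_C$ outside $C$,
\[
\int t^2\le\frac1\lambda\int_C|\nabla t|^2+t_C\int_Ct+t_C\int_{S^6\setminus C}t
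\le\frac1\lambda\int|\nabla t|^2+\frac1{|C|}\Big(\int t\Big)^2 .
\]

The zonal harmonics $\xi^3-\frac13\xi$ and $\xi^4-\frac6{11}\xi^2+\frac1{33}$ have eigenvalues $24$ and $36$. Their derivatives vanish at $\xi_0=1/3$ and $\xi_0=\sqrt{3/11}$ respectively, and are positive on $(\xi_0,1]$. Each is thus a Neumann eigenfunction of the corresponding cap with exactly one zero. By Sturm's oscillation theorem, $\lambda=24$ and $\lambda=36$ for these caps. Their measures are
\[
|C|=\tfrac12-\tfrac{15}{16}\big(\xi_0-\tfrac23\xi_0^3+\tfrac15\xi_0^5\big),
\]
which equals $17/81$ in the first case and exceeds $0.092>1/11$ in the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Plower}]
Let $t=1-u\cdot x=\frac12|u-x|^2$ and $\bar t=\int t=D/14$. Integration by parts gives $\int e\,u\cdot x=6\int u\cdot x$. Hence $\int et=s+6\bar t$, and
\begin{equation}\label{eq:Q1t}
Q(1,t)=0.2512\,\bar t-\kappa s .
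\end{equation}
The equations for $u$ and $x$ also give
\[
\Delta t=|\nabla(u-x)|^2-(e+6)t .
\]
Multiply by $t$ and integrate. Since $|\nabla t|^2\le2t\,|\nabla(u-x)|^2$, we get
\[
\int(e+6)t^2\ge\frac32\int|\nabla t|^2 .
\]
It follows that
\begin{align*}
Q(t,t)&\le\Big(\frac{25}4+6\kappa\Big)\int t^2-\Big(\frac{3\kappa}2-1\Big)\int|\nabla t|^2\\
&\le12.25\int t^2-0.4997\int|\nabla t|^2 .
\end{align*}
Add the two inequalities of Lemma \ref{Lnash} with weights $11.45$ and $0.8$. Because
\[
\frac{11.45}{24}+\frac{0.8}{36}<0.4997,\qquad 11.45\cdot\frac{81}{17}+0.8\cdot11<64,
\]
we obtain $Q(t,t)\le64\bar t^{\,2}$. By Cauchy--Schwarz, $|Q(1,t)|\le8\sqrt\varepsilon\,\bar t$. Then \eqref{eq:Q1t} yields
\[
D\ge s\,G(s),\qquad G(s):=\frac{14\kappa}{0.2512+8\sqrt{0.2512-\kappa s}} .
\]
The denominator is positive, decreasing and concave, so $G$ is increasing and convex. Both claims follow from $G(0)>3.28$, $G(0.1)>4.16$ and $G'(0.1)>12$.
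\end{proof}

We turn to the upper bound.

\begin{proposition}\label{Pupper}
If $s\le0.1$, then $D\le3.21s$. If $s\ge0.1$, then $D\le(3.07+10.6s)s$.
\end{proposition}

By \eqref{eq:D} and Lemma \ref{Lsmall}, the task is to control the singular values $b_a$. We do so through the moments
\[
A_a=\int(e-6)x_a^2 .
\]

\begin{lemma}\label{Lsingular}
Let $m=\max\{s+10W,\ 2.42s\}$. For every $I\subset\{1,\dots,7\}$,
\begin{equation}\label{eq:singular}
\sum_{a\in I}(1-b_a^2)\le0.7m+2.1\sum_{a\in I}A_a .
\end{equation}
\end{lemma}

\begin{proof}
Let $L_{ab}=x_a\nabla_b-x_b\nabla_a$ be the rotational Killing fields, and define
\[
M_a(f)=\sum_b\norm{L_{ab}f}^2=\int|\nabla_af|^2+x_a^2|\nabla f|^2 .
\]
Each $L_{ab}$ preserves the degree of a spherical harmonic, so different degrees are orthogonal for $M_a$. Moreover $\sum_aM_a(f)=2\norm{\nabla f}^2$.

The difference $\norm{\nabla f}^2-M_a(f)$ is the quadratic form of the Casimir operator of the group $SO(6)$ fixing the $x_a$-axis. On harmonics of degree $\ell$, its eigenvalues are $i(i+4)$ with $0\le i\le\ell$. As $\lambda_\ell-\ell(\ell+4)=\ell$, we find
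\begin{equation}\label{eq:M}
2\norm{w}^2\le M_a(w)\le E,\qquad\sum_aM_a(w)=2E .
\end{equation}

Since $M_a(x_a)=6/7$ and $M_a(x_b)=1/7$ for $b\ne a$,
\[
M_a(u)=\tfrac57b_a^2+1-W+M_a(w).
\]
The second identity in \eqref{eq:stress} reads $2M_a(u)+3(A_a+\frac67)=6+s$. Combining the two,
\[
1-b_a^2=0.7\mu_a+2.1A_a,\qquad\text{where }\ \mu_a=2M_a(w)-s-2W .
\]

It remains to check that $\sum_{a\in I}\mu_a\le m$ for nonempty $I$. For a single index, \eqref{eq:M} and $E=s+6W$ give $\mu_a\le s+10W$. If $|I|=j\ge2$, then \eqref{eq:M} and \eqref{eq:small1} give
\begin{align*}
\sum_{a\in I}\mu_a&\le4E-4(7-j)\norm{w}^2-j(s+2W)\\
&=2s-(j-2)\big(s-2\norm{w}^2\big)+(24-2j)|c|^2\le2.42s .\qedhere
\end{align*}
\end{proof}

Stability gives two upper bounds for the moments.

\begin{lemma}\label{Lmoments}
For each $a$,
\begin{equation}\label{eq:A1}
A_a\le0.364-s .
\end{equation}
In addition, there are numbers $\omega_a\ge0$ with $\sum_a\omega_a\le0.45E$ such that
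\begin{equation}\label{eq:A2}
b_a^2A_a\le\Big(1-\frac{A_a}{0.9}\Big)\omega_a .
\end{equation}
\end{lemma}

\begin{proof}
For $f=\sqrt{1+x_a^2}$ we compute
\[
\int|\nabla f|^2=\frac{15}8\int_0^1\frac{\xi^2(1-\xi^2)^3}{1+\xi^2}\,d\xi
=\frac{15}8\Big(\frac{664}{105}-2\pi\Big)<0.0762 .
\]
Thus \eqref{eq:stable} gives $\kappa(s+A_a)\le0.0762+\frac87\cdot0.2512$, which implies \eqref{eq:A1}.

Now let $\beta\in\R$ and take
\[
f=x_a-\beta(u_a-c_a)=(1-\beta b_a)x_a-\beta w_a .
\]
The function $u_a$ lies in the kernel of $\Delta+e$, and $\int ex_a=0$. Hence
\[
\int|\nabla f|^2-ef^2=\int|\nabla x_a|^2-e(x_a+\beta c_a)^2\le-A_a .
\]
Together with \eqref{eq:stable}, this gives $\kappa A_a\le(1-\kappa)\norm{\nabla f}^2+\frac{25}4\norm{f}^2$. Therefore
\begin{equation}\label{eq:beta}
A_a\le0.9(1-\beta b_a)^2+\beta^2\omega_a,
\end{equation}
where $\kappa\omega_a=(1-\kappa)\norm{\nabla w_a}^2+\frac{25}4\norm{w_a}^2$. By \eqref{eq:basic}, $\sum_a\omega_a\le0.45E$.

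Note that $A_a<0.9$ by \eqref{eq:A1}, so \eqref{eq:A2} is trivial if $b_a=0$. Otherwise it follows from \eqref{eq:beta} on choosing $\beta$ with $\beta b_a=1-A_a/0.9$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pupper}]
Let $P=\sum_a(1-b_a^2)_+$. By Lemma \ref{Lsingular},
\begin{equation}\label{eq:P}
P\le0.7m+2.1\sum_a(A_a)_+,\qquad b_a^2\ge1-0.7m-2.1A_a .
\end{equation}
Since $\sum_a(1-b_a^2)=7W\ge0$, we also have $\sum_a(b_a^2-1)_+\le P$.

Suppose that all $b_a\ge b_*$, where $0<b_*<1$. For $b_a\le1$ we have $(1-b_a)^2\le\frac{1-b_*}{1+b_*}(1-b_a^2)$, and for $b_a>1$ we have $(1-b_a)^2\le\frac14(b_a^2-1)^2$. Hence
\begin{equation}\label{eq:Dupper}
D\le\frac{1-b_*}{1+b_*}\,P+\frac{P^2}4+7W .
\end{equation}

\emph{Case 1: $s\le0.1$.} By \eqref{eq:small1}, $m\le\frac83s$ and $\sum_a\omega_a\le0.9s$. We claim that every $A_a<0.16$.

Suppose instead that $A=A_a\ge0.16$. From \eqref{eq:A2} and \eqref{eq:P},
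\[
A\big(1-\tfrac{28}{15}s-2.1A\big)\le(0.9-A)s .
\]
Rearranging and using \eqref{eq:A1}, we get $A\le0.364$ and
\[
A(1-2.1A)-\big(0.9+\tfrac{13}{15}A\big)\min\{0.1,\ 0.364-A\}\le0 .
\]
The left side is concave in $A$ on each of the intervals $[0.16,0.264]$ and $[0.264,0.364]$. At the three endpoints it exceeds $0.002$, $0.004$ and $0.08$ respectively. This contradiction proves the claim.

Now \eqref{eq:P} gives $b_a^2>0.477$, so we may take $b_*=0.69$. By \eqref{eq:A2},
\[
\sum_a(A_a)_+\le\frac{0.9s}{0.477}\le1.89s,
\]
and so $P\le6s$. Then \eqref{eq:Dupper} gives
\[
D\le0.19\cdot6s+9s^2+\tfrac76s\le3.21s .
\]

\emph{Case 2: $s\ge0.1$.} By \eqref{eq:small2}, $m\le2.45s$ and $\sum_a\omega_a\le0.8415s$. From \eqref{eq:P} and \eqref{eq:A1},
\[
b_a^2\ge1-1.715s-2.1A_a\ge0.2356+0.385s>0.274,
\]
so we may take $b_*=0.52$. If $A_a>0$, the same two inequalities give
\[
2.7b_a^2-\Big(1-\frac{A_a}{0.9}\Big)\ge1.7-4.64(s+A_a)\ge1.7-4.64\cdot0.364>0 .
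\]
Thus $(A_a)_+\le2.7\omega_a$ by \eqref{eq:A2}, and
\[
P\le(1.715+2.1\cdot2.7\cdot0.8415)s\le6.5s .
\]
Finally, \eqref{eq:Dupper} gives
\[
D\le0.316\cdot6.5s+\tfrac14(6.5s)^2+1.015s\le(3.07+10.6s)s .\qedhere
\]
\end{proof}

\section{Main Results}

Comparing the two estimates for $D$ gives the gap theorem.

\begin{theorem}\label{Tgap}
Let $u:S^6\to S^k$ be a smooth nonconstant harmonic map satisfying \eqref{eq:stable}. Then $u$ is the restriction of a linear isometric embedding. In particular, this holds whenever the lowest eigenvalue of $-\Delta-|\nabla u|^2$ is at least $-25/4$.
\end{theorem}

\begin{proof}
By Lemma \ref{Lsmall}, $s\ge0$. If $0<s\le0.1$, Propositions \ref{Plower} and \ref{Pupper} give $3.28\le3.21$. If $s\ge0.1$, they give $2.96+12s\le3.07+10.6s$, which forces $s<0.08$. Hence $s=0$. By \eqref{eq:small1}, $W=0$, so $u=Bx$. Since $|u|=1$, the map $B$ is isometric.
\end{proof}

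\begin{proof}[Proof of Theorem \ref{Ttangent}]
The singular set of $U$ is discrete by \cite{SU84} and invariant under dilations. Therefore $u=U|_{S^6}$ is a smooth nonconstant harmonic map. If $u_{k+1}\ge0$, then $u_{k+1}$ is superharmonic on $S^6$ and hence constant. The equation gives $eu_{k+1}=0$, so $u_{k+1}=0$. In either case of the theorem, Lemma \ref{Lstable} applies, and Theorem \ref{Tgap} gives the conclusion.
\end{proof}

This identifies the top stratum of the singular set in all dimensions.

\begin{proposition}
Let $\Omega\subset\R^n$ with $n\ge7$, and let $U:\Omega\to S^k$ be energy minimizing. Assume that $U$ takes values in $S^k_+$ or that $k\ge10^4$. Outside a set of Hausdorff dimension at most $n-8$ (empty if $n=7$), every singular point has a tangent map of the form
\[
(x,y)\mapsto Ox/|x|,\qquad(x,y)\in\R^7\times\R^{n-7},
\]
in suitable orthonormal coordinates.
\end{proposition}

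\begin{proof}
By the stratification theorem \cite[Chapter 3]{S96}, every singular point outside such a set has a nonconstant minimizing tangent map which is invariant under translations along an $(n-7)$-dimensional subspace. Its cross-section is a minimizing tangent map on $\R^7$, to which Theorem \ref{Ttangent} applies.
\end{proof}

To prove Theorem \ref{Tentire} we use the standard monotonicity, compactness and small energy regularity theorems for minimizers \cite{SU82,S96}. We also use the following form of the asymptotic theorem of Simon \cite{S83,S85} and Adams--Simon \cite{AS}. Suppose an energy minimizing map $U:\R^n\to S^k$ has a tangent map at infinity $u(x/|x|)$ with $u$ smooth, and every Jacobi field along $u$ is tangent to a family of harmonic maps. Then $U(r\,\cdot)-u=O(r^{-\alpha})$ in $C^2(S^{n-1})$ as $r\to\infty$, for some $\alpha>0$.

\begin{proof}[Proof of Theorem \ref{Tentire}]
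We first show that
\begin{equation}\label{eq:entire}
\int_{\R^7}|\nabla U|^2F^2\le\int_{\R^7}|\nabla F|^2\qquad\text{for all }F\in C_c^\infty(\R^7).
\end{equation}
The function $U_{k+1}\ge0$ is superharmonic. It therefore either vanishes identically or is locally bounded below by positive constants. In the first case, \eqref{eq:entire} is the second variation inequality for $F\mathbf e_{k+1}$. In the second, it follows by testing the last component of \eqref{eq:harmonic} with $F^2/U_{k+1}$.

By \eqref{eq:entire}, the ratios $R^{-5}\int_{B_R}|\nabla U|^2$ are bounded. They increase to a positive limit, so $U$ has a nonconstant minimizing tangent map at infinity. By Theorem \ref{Ttangent}, we may choose coordinates in the target in which this map is $x/r$, where $r=|x|$.

If $U$ has a singular point $p$, Theorem \ref{Ttangent} shows that the energy density at $p$ equals the density at infinity. By monotonicity $U$ is then homogeneous about $p$, and the conclusion holds with $\theta=\pi/2$. From now on we assume that $U$ is smooth.

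The Jacobi operator of the inclusion $S^6\subset S^k$ acts as $-\Delta-6$ on normal fields, and as the Hodge Laplacian minus $10$ on tangent fields. Its nonpositive eigenvalues are:
\begin{itemize}
\item $-6$, for the constant normal fields;
\item $-4$, for the fields $\nabla x_a$;
\item $0$, for the fields generated by rotations of $S^k$.
\end{itemize}
The asymptotic theorem therefore gives $v:=U-x/r=O(r^{-\alpha})$. Elliptic estimates give the corresponding bounds for derivatives.

An eigenvalue $\mu$ produces homogeneous Jacobi fields of the degrees $\gamma$ with $\gamma(\gamma+5)=\mu$. The only such degrees in $(-3,0)$ are $-1$ and $-2$. The fields of degree $-1$ are generated by translations of $\R^7$. Those of degree $-2$ are $r^{-2}\mathbf c$, with $\mathbf c\perp\R^7$ constant.

The component of $v$ along $x/r$ is $-|v|^2/2$, and its orthogonal component solves the Jacobi equation with a quadratic error. By separation of variables, a bound $v=O(r^{-\alpha})$ thus gives an expansion of $v$ in decaying homogeneous Jacobi fields, with remainder $O(r^{-\alpha'})$ for any $\alpha'<2\alpha$. We iterate this, and translate the domain to remove the term of degree $-1$. The result is
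\begin{equation}\label{eq:expansion}
U=\frac xr+r^{-2}\mathbf c+O(r^{-11/4}),
\end{equation}
with the corresponding estimate for first derivatives.

For $1\le a<b\le7$, consider the rotational Jacobi field
\[
J=(x_a\partial_b-x_b\partial_a)U-(U_a\mathbf e_b-U_b\mathbf e_a).
\]
It satisfies $J\cdot U=0$ and $\Delta J+|\nabla U|^2J=-2\langle\nabla U,\nabla J\rangle U$. The first two terms of \eqref{eq:expansion} contribute nothing to $J$, so $J=O(r^{-11/4})$.

By \cite[Theorem 1]{FS}, inequality \eqref{eq:entire} implies that $\Delta h+|\nabla U|^2h=0$ has a positive solution on $\R^7$. Let $\eta$ be a cutoff function which equals $1$ on $B_R$, is supported in $B_{2R}$, and satisfies $|\nabla\eta|\le2/R$. Integrating by parts,
\begin{align*}
\int_{\R^7}h^2\Big|\nabla\frac{\eta J}h\Big|^2
&=\int_{\R^7}|\nabla(\eta J)|^2-|\nabla U|^2\eta^2|J|^2\\
&=\int_{\R^7}|J|^2|\nabla\eta|^2=O(R^{-1/2}).
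\end{align*}
Letting $R\to\infty$, we find $J=h\mathbf d$ for a constant vector $\mathbf d$. Then $\mathbf d\cdot U=0$, and \eqref{eq:expansion} shows that $\mathbf d\perp\R^7$. The definition of $J$ now gives $\mathbf d\cdot J=0$. Hence $J=0$.

Thus $U$ is $SO(7)$-equivariant, so $U=(\varphi(r)x/r,\psi(r))$ with $\psi$ taking values in the orthogonal complement of $\R^7$. The components of $\psi$ are regular radial solutions of the same linear equation $\Delta\psi+|\nabla U|^2\psi=0$. They are therefore constant multiples of a single function. Since $\varphi^2+|\psi|^2=1$, the map $U$ has the stated form.
\end{proof}

\end{document}
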